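\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{asp}{Assumption}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sF}{\mathsf F}
\newcommand{\sA}{\mathsf A}
\newcommand{\sx}{\mathsf x}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\ii}{\mathrm i}
\newcommand{\1}{\mathbf 1}
\newcommand{\Pp}{\Pi^{\perp}}
\newcommand{\para}[1]{\smallskip\noindent{\bf #1}}
\DeclareMathOperator{\re}{Re}

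\begin{document}

\title{Stochastic Acceleration at Fixed Coupling:\\ A Brownian Limit for Undamped Second-Order Systems in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns Newton's equation in a frozen planar potential, with no damping, no noise, and no parameter of the medium sent to zero. The potential is a sum of weak radial scatterers with separated supports and bounded free path. We show that the diffusively rescaled trajectory converges to a nondegenerate Brownian motion. This holds for almost every radial profile in a H\"older class, at every sufficiently high fixed energy, and for every stationary ergodic law of the positions and charges. The force is not Lipschitz continuous, but almost every initial condition has a unique trajectory. We also obtain Gaussian large deviations upper bounds for every array of such scatterers, and a local large deviations principle for periodic arrays. The proof uses no invariant cones. It reduces the dynamics exactly to a parabolic equation in divergence form with exponentially decaying memory.
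\end{abstract}

\section{Introduction}\label{sec:int}
Second-order equations in random environments have received much attention in the last decade, mostly under strong damping. Cerrai and Freidlin \cite{CF} proved a large deviations principle (LDP) for the strongly damped Langevin equation. Puhalskii \cite{Puh} treated fully coupled first-order diffusions with two time scales. Nguyen and Yin \cite{NY} combined the two settings and studied averaging and large deviations for
\begin{equation}\label{eq:NY}
\eps^2\ddot X^\eps_t=F^\eps_t(X^\eps_t,\xi^\eps_t)-\lambda^\eps_t(X^\eps_t,\xi^\eps_t)\dot X^\eps_t .
\end{equation}
Two hypotheses are essential in \cite{NY}. The friction is bounded below. The statistics of the fast process $\xi^\eps$ are also supplied from outside: either it is a nondegenerate diffusion, or a local LDP for the first-order system is assumed.

The main motivation for \eqref{eq:NY} is the stochastic acceleration problem of Kesten and Papanicolaou \cite{KP}, in which neither hypothesis holds. Its Hamiltonian form is
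\begin{equation}\label{eq:newton}
\ddot X_t=-\nabla V(X_t),\qquad \tfrac12|\dot X_t|^2+V(X_t)=E,
\end{equation}
where $V$ is a stationary random potential that does not depend on time and is small compared with $E$. The rescaled position $X^\eps_t=\eps X_{t/\eps^2}$ solves $\eps^3\ddot X^\eps=-\nabla V(X^\eps/\eps)$. This is a fully coupled second-order fast-slow system without friction, whose fast process is the medium seen from the particle. The basic question is whether $X^\eps$ converges to a Brownian motion when $V$ and $E$ are kept fixed.

The known limit theorems send the coupling to zero. The velocity then converges to a diffusion; see \cite{KP} for dimension $d\ge3$ and \cite{DGL,KR2} for $d=2$. Komorowski and Ryzhik \cite{KR1} obtained spatial diffusion for $d\ge3$ on time scales limited by a power of the coupling. Results of the same type hold for the random Lorentz gas at vanishing density \cite{LT}. Dolgopyat and Koralov \cite{DK} reach infinite times for non-gradient forces in $d\ge4$, where the speed grows and the effective coupling vanishes by itself.

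With all parameters fixed, diffusion is known for certain periodic hyperbolic systems. These include the Lorentz gas \cite{BS}, Coulombic potentials \cite{Kn}, and soft billiards with an invariant cone field \cite{BT}; see also \cite{DL}. The recent survey \cite{DeL} describes the aperiodic case as open even for hard scatterers, for which mixing properties are studied in \cite{CL}. Weak potentials bring a further difficulty, since they focus as well as disperse. Knauf and Schumacher \cite{KS} rule out uniform hyperbolicity for bounded smooth potentials at high energy, and ask whether the asymptotic velocity vanishes there. For smooth periodic potentials it does not, because of KAM tori \cite{AK}. For numerical studies of soft scatterers see \cite{AD,Kl}.

We answer the basic question for the planar potentials
\begin{equation}\label{eq:alloy}
V(x)=\sum_i q_iW(|x-x_i|).
\end{equation}
Here $W$ vanishes outside $[0,1]$, the unit discs around the $x_i$ are uniformly separated and leave a bounded free path, and the charges satisfy $0<q_-\le|q_i|\le1$. Fix $\beta\in(1/2,1)$ and consider profiles for which $\sqrt r\,W'(r)$ is H\"older continuous with exponent $\beta-1/2$ and vanishes at $0$ and $1$. The force is then H\"older continuous away from the centres and is $O(r^{\beta-1})$ near them. Our main result, stated in full as Theorem \ref{thm:ex}, is the following.

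\medskip\noindent
{\it For almost every such profile $W$, every fixed energy $E\ge E_0$, and every stationary ergodic law of $\{(x_i,q_i)\}$, the process $X^\eps$ converges to a Brownian motion with a deterministic positive definite covariance.}
\medskip

No mixing or isotropy is required of the medium, and periodic arrays are included. The ratio $\sup|V|/E$ may be as small as one likes, but it does not change with $\eps$. We know of no earlier invariance principle for \eqref{eq:newton} in a weak potential of fixed strength.

Some limits of the result should be stated. It concerns the plane, and it does not cover $C^2$ potentials or overlapping scatterers. The question remains open for smooth random potentials with finite range of dependence. Because of the KAM tori just mentioned, a theorem valid for all ergodic arrays cannot hold for smooth profiles. Convergence is in probability with respect to the medium, as in \cite{KV}, and an exact large deviations rate is obtained only for periodic arrays.

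Our approach is to eliminate the high Fourier modes of the direction of motion, using Zwanzig's projection identity \cite{Zw}. The two main estimates say that the resulting memory kernel decays exponentially and that the reduced equation is coercive. Several ideas are borrowed. The description of a radial scatterer by its deflection angle is classical; see \cite{DL,BT}. Our condition on that angle is a variant of the irregularity of Catellier and Gubinelli \cite{CG}. Galeati and Gubinelli \cite{GG1,GG2} showed that such irregularity is prevalent and applied it to rough shear flows; see also \cite{CCW}. The estimate for free flight is a form of velocity averaging \cite{GLPS}. Splitting a transfer operator into frequency bands is familiar from hyperbolic dynamics \cite{BaT}. The reduced equation is treated by the exponential weights of Davies \cite{Da} and the corrector method of Papanicolaou and Varadhan \cite{PV}.

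Section \ref{sec:main} treats general scatterers with irregular deflection. The results are stated in Section \ref{sec:re} and proved in Section \ref{sec:proof}. Section \ref{sec:per} gives the local LDP for periodic arrays. Section \ref{sec:ex} verifies the hypotheses for \eqref{eq:alloy}.

\section{Undamped Second-Order Systems with Irregular Scatterers}\label{sec:main}

\subsection{Notation, Formulation, and Results}\label{sec:re}
Let $\T=\R/2\pi\mathbb Z$, $e(\vp)=(\cos\vp,\sin\vp)$, and $x\wedge y=x^1y^2-x^2y^1$. An \emph{array} is a countable family $\omega=\{(x_i,W_i)\}$ of centres in $\R^2$ and profiles vanishing on $[1,\infty)$. Its potential is $V(x)=\sum_iW_i(|x-x_i|)$, and $B_i$ is the open unit disc around $x_i$. We choose the unit of time so that the speed outside the discs is one.

An oriented line through $x$ with direction $e(\vp)$ has impact parameter $\ell=(x-x_i)\wedge e(\vp)$ relative to $B_i$. The lines meeting $B_i$ form the set
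\[
M_i=\{i\}\times(-1,1)\times\T,
\]
which carries the probability measure $d\ell\,d\vp/4\pi$. Put $M=\bigcup_iM_i$. For $\rho\in\mathcal R:=\{2/n:n\ge1\}$, let $\mathcal J_\rho$ be the partition of $(-1,1)$ into intervals of length $\rho$.

\begin{asp}\label{asp:geo}
There are $\delta_0,H>0$ such that $|x_i-x_j|\ge2+\delta_0$ for $i\ne j$, and every segment of length $H$ meets some $B_i$. We put $L=H+2$.
\end{asp}

\begin{asp}\label{asp:irr}
(i) For almost every $\ell$, a particle entering $B_i$ along $(i,\ell,\vp)$ has a unique motion in $B_i$ and leaves after a time $\tau_i(\ell)\le C_0$. By radial symmetry it leaves along a line $(i,\ell,\vp+\Theta_i(\ell))$.

(ii) There are $\theta\in(0,1)$ and $\gamma,\rho_0>0$ such that
\begin{equation}\label{eq:irr}
\Big|\frac1\rho\int_Je^{\ii m\Theta_i(\ell)}d\ell\Big|\le\rho^\gamma
\end{equation}
for all $i$, all $\rho\in\mathcal R\cap(0,\rho_0]$, all $J\in\mathcal J_\rho$, and all integers $m$ with $\rho^{-\theta}\le|m|\le\rho^{-1}$.
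\end{asp}

\begin{rem}
Condition \eqref{eq:irr} says that a beam of width $\rho$ is spread over angles larger than $\rho^\theta$. It involves only small scales, so the deflections $\Theta_i$ may be uniformly small. The same profile may be used at every centre.
\end{rem}

A point of $M$ is an initial condition for \eqref{eq:newton}, with the particle entering the disc at time zero. We write $\mathbf P_i$ and $\mathbf E_i$ when this point is uniform on $M_i$. A \emph{stationary ergodic array} is a marked point process whose law $\PP$ is invariant and ergodic under the translations of $\R^2$, and which satisfies both assumptions almost surely with nonrandom constants.

\begin{thm}\label{thm:ip}
For every stationary ergodic array there is a nonrandom positive definite matrix $D$ with the following property. Let $\nu_\omega$ be absolutely continuous probability measures on $M$, depending measurably on $\omega$. Let $w^D$ be a centred Brownian motion with covariance $D$, and put $X^\eps_t=\eps X_{t/\eps^2}$. Then for every bounded continuous $\Phi$ on $C(\R_+,\R^2)$,
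\[
\int\Phi(X^\eps)\,d\nu_\omega\longrightarrow \mathbf E\,\Phi(w^D)\quad\text{in $\PP$-probability as }\eps\to0 .
\]
\end{thm}

\begin{cor}\label{cor:rec}
In almost every realization of a stationary ergodic array, almost every trajectory returns infinitely often to the disc from which it starts.
\end{cor}

The next result requires no stationarity.

\begin{thm}\label{thm:gauss}
There are $C,c>0$, depending only on the constants in Assumptions {\rm\ref{asp:geo}} and {\rm\ref{asp:irr}}, such that every array satisfying them obeys
\[
\mathbf P_i\Big(\sup_{s\le t}|X_s-X_0|\ge r\Big)\le Ct^3e^{-cr^2/t}\qquad\text{for all } i,\ t\ge1,\ r>0 .
\]
In particular, $\limsup_{t\to\infty}t^{-1}\log\mathbf P_i(|X_t-X_0|\ge vt)\le-cv^2$ for every $v>0$.
\end{thm}

\subsection{Proofs of Theorems \ref{thm:ip} and \ref{thm:gauss}}\label{sec:proof}
The letters $C,c$ denote positive constants that may change from line to line. They depend only on the constants in the two assumptions until the cutoff $N$ is fixed after Proposition \ref{prop:form}. Inner products are conjugate linear in the first argument.

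\subsubsection{A Road Map}
Let $b_{ij}(\vp)=(x_j-x_i)\wedge e(\vp)$. Scattering and free flight are the maps
\[
S(i,\ell,\vp)=(i,\ell,\vp+\Theta_i(\ell)),\qquad F(i,\ell,\vp)=(j,\ell-b_{ij}(\vp),\vp),
\]
where $B_j$ is the next disc on the line. Note that $|x_j-x_i|\le L$. Both maps are measure-preserving bijections of $M$ up to null sets, and $T=F\circ S$ takes one entrance to the next. Let $Z_n$ be the centre of the disc entered at step $n$, and $t_n$ the entrance time. Then $\delta_0\le t_{n+1}-t_n\le C$, and $|X_t-Z_n|\le L+1$ for $t_n\le t\le t_{n+1}$.

On $L^2(M)$ define the unitary operators $\sS f=f\circ S$, $\sF f=f\circ F$, and $U=\sS\sF$, so that $Uf=f\circ T$. Write $f=\sum_mf_m(i,\ell)e^{\ii m\vp}$. Let $\Pi_N$ be the projection onto $|m|\le N$, and let $\sA_\rho$ average in $\ell$ over each interval of $\mathcal J_\rho$. Put
\[
|f|_\rho^2=\sum_m\min(1,\rho|m|)^2\|f_m\|^2 .
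\]
The operator $\sS$ multiplies $f_m$ by $e^{\ii m\Theta_i(\ell)}$. Hence it commutes with $\Pi_N$ and preserves $|\cdot|_\rho$. The operator $\sA_\rho$ also commutes with $\Pi_N$.

\para{Step 1:} Regularity in $\vp$ at both ends of a free flight gives regularity in $\ell$ (Section \ref{sec:flight}).

\para{Step 2:} By \eqref{eq:irr}, scattering destroys regularity in $\ell$ for high angular modes. So the angular frequency can hardly have a high local maximum along a sequence of collisions. This gives exponential decay of the memory (Section \ref{sec:mem}).

\para{Step 3:} The same two facts give a Poincar\'e inequality whose constant is only polylogarithmic in the cutoff (Section \ref{sec:poin}). The memory is therefore a small perturbation of a coercive form, and Theorem \ref{thm:gauss} follows (Section \ref{sec:red}).

\para{Step 4:} We homogenize the reduced equation and return to the trajectories (Sections \ref{sec:hom} and \ref{sec:com}).

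\subsubsection{Regularity from Free Flight}\label{sec:flight}

\begin{lm}\label{lm:flight}
For all small $\rho\in\mathcal R$, all $N\ge1$, and $u=\sF^{\pm1}h$ with $h\in L^2(M)$,
\begin{gather}
\|(1-\sA_\rho)u\|\le C(|u|_\rho+|h|_\rho),\label{eq:f1}\\
\|(1-\sA_\rho)\Pi_N\sF^{\pm1}\Pi_N\|\le C\sqrt{\rho N}.\label{eq:f2}
\end{gather}
\end{lm}

\begin{proof}
We treat $\sF$; for $\sF^{-1}$ follow the lines backwards. Fix $i$ and $J\in\mathcal J_\rho$. At most $C$ other centres $x_j$ lie within distance $L$ of $x_i$. Each $b_{ij}$ is a sinusoid of amplitude at least $2+\delta_0$, so $|b_{ij}'|\ge c$ wherever $|b_{ij}|\le2$.

The line $(i,\ell,\vp)$ is tangent to $B_j$ exactly when $|\ell-b_{ij}(\vp)|=1$. The angles for which this happens for some such $j$ and some $\ell\in\overline J$ thus form at most $C$ closed arcs of length at most $C\rho$. If $A$ is a complementary arc, the next disc $B_j$ is the same throughout $J\times A$, and $|b_{ij}'|\ge c$ on $A$.

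Let $G$ be the set of angles at distance more than $\rho/c$ from the tangency arcs. For $\ell_1,\ell_2\in J$ and $\vp\in G\cap A$, define $\psi(\vp)\in A$ by $b_{ij}(\psi(\vp))=b_{ij}(\vp)+\ell_2-\ell_1$. Then $\psi$ is injective on $G$, and
\begin{equation}\label{eq:psi}
|\T\setminus G|+|\T\setminus\psi(G)|+\sup_G|\psi(\vp)-\vp|+\sup_G|\psi'-1|\le C\rho .
\end{equation}
The points $F(i,\ell_1,\vp)$ and $F(i,\ell_2,\psi(\vp))$ differ only in their angle.

Write $v_k=u(i,\ell_k,\cdot)$ for $k=1,2$. Change variables from $\ell_2$ to $s=\psi(\vp)-\vp$, for which $|d\ell_2/ds|\le L$. Since $F$ preserves measure,
\begin{equation}\label{eq:star}
\sum_{i,J}\frac1\rho\iint_{J^2}\|v_1-v_2\circ\psi\|^2_{L^2(G)}d\ell_1d\ell_2
\le\frac C\rho\int_{|s|\le C\rho}\|h-h(\cdot,\cdot,\cdot+s)\|^2ds\le C|h|_\rho^2 .
\end{equation}
Also $\|(1-\sA_\rho)u\|^2$ is a fixed multiple of $\sum_{i,J}\rho^{-1}\iint_{J^2}\|v_1-v_2\|^2_{L^2(\T)}d\ell_1d\ell_2$. By \eqref{eq:psi}, every $p\in C^1(\T)$ satisfies
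\begin{equation}\label{eq:elem}
\|p\circ\psi-p\|_{L^2(G)}\le C\rho\|p'\|,\qquad\|p\|\le C\|p\|_{L^2(G)}+C\rho\|p'\| .
\end{equation}
The second bound is the Poincar\'e inequality on arcs of length $C'\rho$, at least half of each of which lies in $G$.

To prove \eqref{eq:f1}, let $p_k=\Pi_{1/\rho}v_k$ and $\epsilon_k=\|v_k-p_k\|+\rho\|p_k'\|$. Then \eqref{eq:elem} gives
\[
\|v_1-v_2\|\le C\|p_1-p_2\|_{L^2(G)}+C(\epsilon_1+\epsilon_2)\le C\|v_1-v_2\circ\psi\|_{L^2(G)}+C(\epsilon_1+\epsilon_2).
\]
Square, integrate, and sum. The terms $\epsilon_k$ contribute at most $C|u|_\rho^2$, and \eqref{eq:star} bounds the rest.

To prove \eqref{eq:f2}, we may assume $\rho N\le1$. Let $g$ be a trigonometric polynomial of degree at most $N$ with $\|g\|=1$. Then $\|g\|_\infty\le C\sqrt N$ and $\|g'\|\le N$. Restrict $\int\bar gv_1$ to $G$ and $\int\bar gv_2$ to $\psi(G)$, and change variables in the second integral. By \eqref{eq:psi} and \eqref{eq:elem},
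\[
\Big|\int_\T\bar g(v_1-v_2)\Big|\le C\|v_1-v_2\circ\psi\|_{L^2(G)}+C\sqrt{\rho N}\,(\|v_1\|+\|v_2\|).
\]
Taking the supremum over $g$ bounds $\|\Pi_N(v_1-v_2)\|$. Now use \eqref{eq:star} and the bound $|h|_\rho\le\rho N\|h\|$ for $h=\Pi_Nh$.
\end{proof}

\subsubsection{Decay of the Memory}\label{sec:mem}
A \emph{weight} is multiplication by a function that is constant on each $M_i$ and has modulus at most one. Weights commute with $\sS$, $\Pi_N$, and $\sA_\rho$. Fix $\kappa\in(1,1/\theta)$.

\begin{lm}\label{lm:peak}
There is $\sigma>0$ such that for all large $N$ and all weights $w$,
\[
\big\|\Pi_NU\,w\,(\Pi_N-\Pi_{N^{1/\kappa}})\,U\Pi_N\big\|\le N^{-\sigma}.
\]
\end{lm}

\begin{proof}
Put $\Delta=\Pi_N-\Pi_{N^{1/\kappa}}$ and $Q=\Pi_N\sF\Pi_N$. The operator equals $\sS Q(w\Delta\sS)Q$. Choose $\rho\in\mathcal R$ between $N^{-1/(\kappa\theta)}$ and $2N^{-1/(\kappa\theta)}$. All modes of $\Delta$ satisfy $\rho^{-\theta}\le|m|\le\rho^{-1}$, so \eqref{eq:irr} gives $\|\sA_\rho w\Delta\sS\sA_\rho\|\le\rho^\gamma$. By \eqref{eq:f2} and its adjoint, both $(1-\sA_\rho)Q$ and $Q(1-\sA_\rho)$ have norm at most $C\sqrt{\rho N}$. The norm in question is thus at most $\rho^\gamma+C\sqrt{\rho N}$. This proves the lemma, since $\kappa\theta<1$.
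\end{proof}

From now on $\Pi=\Pi_N$ and $\Pp=1-\Pi_N$.

\begin{prop}\label{prop:mem}
There is $c_0>0$ such that for all large $N$, all $n\ge1$, and all weights $w_1,\dots,w_n$,
\[
\big\|\Pi U\,(w_1\Pp U)(w_2\Pp U)\cdots(w_n\Pp U)\,\Pi\big\|\le N^{-c_0n}.
\]
\end{prop}

\begin{proof}
Let $N_j=N^{\kappa^j}$, $\Delta_0=\Pi$, and $\Delta_j=\Pi_{N_j}-\Pi_{N_{j-1}}$ for $j\ge1$. Expanding each $\Pp$ as $\sum_{j\ge1}\Delta_j$ produces the terms
\[
\Delta_0U\,(w_1\Delta_{j_1}U)\cdots(w_n\Delta_{j_n}U)\,\Delta_0,\qquad j_1,\dots,j_n\ge1 .
\]
Set $j_0=j_{n+1}=0$, and call $p\in\{1,\dots,n\}$ a \emph{peak} if $j_p\ge\max(j_{p-1},j_{p+1})$. At a peak, Lemma \ref{lm:peak} gives
\[
\|\Delta_{j_{p-1}}Uw_p\Delta_{j_p}U\Delta_{j_{p+1}}\|\le N_{j_p}^{-\sigma}.
\]
Peaks of the same parity involve different factors $U$. Taking the geometric mean of the bounds for the two parities, we see that the term has norm at most $\prod_pN^{-\sigma\kappa^{j_p}/2}$, the product being over all peaks.

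From an index that is not a peak, move to a neighbour with a strictly larger value, and repeat. This assigns to each $k$ a peak $p$ with $j_p\ge j_k+|p-k|$. A peak $p$ thus receives fewer than $2j_p$ indices, each of value at most $j_p$. Hence
\[
\sum_{k=1}^nj_k\le2\sum_pj_p^2\le C\sum_p\kappa^{j_p},
\]
and the term has norm at most $N^{-c(j_1+\dots+j_n)}$. Summing over $j_1,\dots,j_n$ gives at most $(2N^{-c})^n$.
\end{proof}

\subsubsection{A Poincar\'e Inequality}\label{sec:poin}
Let $f^\circ_i$ be the mean of $f$ on $M_i$, and let $f^\circ$ equal $f_i^\circ$ on each $M_i$. Define
\[
[f]_i^2=\sum_je^{-|x_j-x_i|}\|f-f_i^\circ\|^2_{L^2(M_j)},\qquad\mathcal E(f)=\sum_i[f]_i^2 .
\]
Let $m_{ij}$ be the measure of $\{z\in M_i:Fz\in M_j\}$. Reversing the orientation of lines shows that $m_{ij}=m_{ji}$.

\begin{prop}\label{prop:poin}
For all large $N$ and all $f\in\Pi L^2(M)$, we have $\mathcal E(f)\le(\log N)^C\|f-Uf\|^2$.
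\end{prop}

\begin{proof}
Put $d_f=\|f-Uf\|$ and $u=\sF f$. Then $\|f-\sS u\|=d_f$, so $|u|_\rho$ and $|f|_\rho$ differ by at most $d_f$.

\para{Passage to a coarser scale.}
Applying \eqref{eq:f1} to $\sF$ and to $\sF^{-1}$ gives
\begin{equation}\label{eq:p1}
\|(1-\sA_\rho)u\|+\|(1-\sA_\rho)f\|\le C(|f|_\rho+d_f).
\end{equation}
Since $\sS\sA_\rho u=f+(\sS u-f)-\sS(1-\sA_\rho)u$, the same bound holds for $\|(1-\sA_\rho)\sS\sA_\rho u\|$.

Fix $i$ and $J$, and let $\chi(m)=\rho^{-1}\int_Je^{\ii m\Theta_i}d\ell$. On this interval, $(1-\sA_\rho)\sS$ multiplies the squared norm of the $m$th mode of $\sA_\rho u$ by
\[
1-|\chi(m)|^2=\frac1{2\rho^2}\iint_{J^2}\big|e^{\ii m\Theta_i(\ell_1)}-e^{\ii m\Theta_i(\ell_2)}\big|^2d\ell_1d\ell_2 .
\]
For small $\rho$ this is at least $1/2$ when $\rho^{-\theta}\le|m|\le\rho^{-1}$. The formula also shows that $1-|\chi(km)|^2\le k^2(1-|\chi(m)|^2)$. Taking $k=\lceil\rho^{-\theta}/|m|\rceil$ for $m\ne0$, we obtain
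\[
1-|\chi(m)|^2\ge\tfrac18\min(1,\rho^\theta|m|)^2\qquad\text{for }|m|\le\rho^{-1}.
\]
Thus $|\Pi_{1/\rho}\sA_\rho u|_{\rho^\theta}\le C(|f|_\rho+d_f)$. The rest of $u$ is bounded by \eqref{eq:p1} and by $\|(1-\Pi_{1/\rho})u\|\le|u|_\rho$. Therefore there are $C_1$ and $\rho_1>0$ with
\begin{equation}\label{eq:p2}
|f|_{\rho^\theta}\le C_1(|f|_\rho+d_f),\qquad0<\rho\le\rho_1 .
\end{equation}
The restriction $\rho\in\mathcal R$ has been removed using $|f|_\rho\le|f|_{2\rho}\le2|f|_\rho$.

\para{Iteration.}
Since $f=\Pi f$, we have $|f|_\rho=\rho N|f|_{1/N}$ for $\rho\le1/N$. Thus \eqref{eq:p2} with $\rho=N^{-1/\theta}$ gives $|f|_{1/N}\le2C_1d_f$ for large $N$. Next apply \eqref{eq:p2} with $\rho=N^{-\theta^k}$ for $k=0,1,\dots$. After at most $C\log\log N$ steps we reach $|f|_{\rho_1}\le(\log N)^Cd_f$. This controls $\|f-\Pi_0f\|$.

Now use \eqref{eq:p1} for two fixed values $\rho=2/n$ and $\rho'=2/(n+1)$ below $\rho_1$. Only constants are measurable with respect to both partitions. Since $\sA_\rho$ has finite rank on $L^2(-1,1)$, the distance from $g\in L^2(-1,1)$ to the constants is at most $C\|(1-\sA_\rho)g\|+C\|(1-\sA_{\rho'})g\|$. Consequently $\|f-f^\circ\|\le(\log N)^Cd_f$, and
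\[
\sum_{i,j}m_{ij}|f_i^\circ-f_j^\circ|^2=\|f^\circ-Uf^\circ\|^2\le(\log N)^Cd_f^2 .
\]

\para{Connectivity.}
Call two centres \emph{visible} if their distance is at most $2L$ and no third centre is within $3/2$ of the segment joining them. Then $m_{ij}\ge c$, because lines passing within $1/4$ of both centres are unobstructed between them.

Suppose instead that a third centre $x_k$ is within $3/2$ of the point $y$ of the segment $[x_i,x_j]$. Put $r=|x_i-x_j|$ and $t=|y-x_i|$. Then
\[
|x_k-y|^2=(1-t/r)|x_k-x_i|^2+(t/r)|x_k-x_j|^2-t(r-t).
\]
If $|x_k-x_j|^2>r^2-3/4$, the right side exceeds $4-2t+t^2-3/4\ge9/4$, a contradiction. By symmetry, both $|x_k-x_i|^2$ and $|x_k-x_j|^2$ are at most $r^2-3/4$. By induction, two centres at distance at most $2L$ are joined by a chain of at most $C$ visible pairs.

Every point of the plane is within $L/2$ of a centre. Hence two centres at distance $r$ are joined by a chain of at most $C(1+r)$ visible pairs. The Cauchy--Schwarz inequality along these chains gives
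\[
\mathcal E(f)\le C\|f-f^\circ\|^2+C\sum_{i,j}m_{ij}|f_i^\circ-f_j^\circ|^2,
\]
which completes the proof.
\end{proof}

\subsubsection{The Reduced Equation and Proof of Theorem \ref{thm:gauss}}\label{sec:red}
On $\Pi L^2(M)$ define
\[
K_k=\Pi U(\Pp U)^{k-1}\Pi,\qquad\cL_s=1-\sum_{k\ge1}s^kK_k .
\]
Inserting $1=\Pi+\Pp$ between the factors of $U^n$ and stopping at the first $\Pi$ gives
\begin{equation}\label{eq:renew}
\Pi U^n\Pi=\sum_{k=1}^nK_k\,\Pi U^{n-k}\Pi,\qquad\text{hence}\qquad\sum_{n\ge0}s^n\Pi U^n\Pi=\cL_s^{-1}\quad(|s|<1).
\end{equation}

\begin{prop}\label{prop:form}
For every large $N$ there are $c_1>0$ and sesquilinear forms $\fa_i^s$, $0\le s\le1$, such that
\begin{equation}\label{eq:bdd}
|\fa_i^s(g,f)|\le C[g]_i[f]_i,\qquad|(\fa_i^s-\fa_i^1)(g,f)|\le C(1-s)[g]_i[f]_i
\end{equation}
whenever $[g]_i$ and $[f]_i$ are finite. The forms are real on real functions and covariant under translations of the array. For $f,g\in\Pi L^2(M)$,
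\begin{equation}\label{eq:coer}
\langle g,\cL_sf\rangle=(1-s)\langle g,f\rangle+s\sum_i\fa_i^s(g,f),\qquad\re\sum_i\fa_i^s(f,f)\ge c_1\mathcal E(f).
\end{equation}
\end{prop}

\begin{proof}
Put
\[
\fa_{i,1}(g,f)=\int_{M_i}\overline{(g-g^\circ)}\,(f-Uf)+\int_{M_i}\overline{(g^\circ-U^*g^\circ)}\,(f-f^\circ)
+\frac12\sum_jm_{ij}\overline{(g_i^\circ-g_j^\circ)}\,(f_i^\circ-f_j^\circ).
\]
Then $|\fa_{i,1}(g,f)|\le C[g]_i[f]_i$. The symmetry of $m_{ij}$ gives $\sum_i\fa_{i,1}(g,f)=\langle g,(1-U)f\rangle$.

For $k\ge2$ put $\fa_{i,k}(g,f)=\langle g,\Pi U\1_{M_i}(\Pp U)^{k-1}\Pi f\rangle$. This form involves only discs with centres within $kL$ of $x_i$. It vanishes if $f$ or $g$ is constant, because $\Pp U1=\Pp U^*1=0$. Subtracting $f_i^\circ$ and $g_i^\circ$ and using Proposition \ref{prop:mem}, we get
\begin{equation}\label{eq:aik}
|\fa_{i,k}(g,f)|\le N^{-c_0(k-1)}e^{kL}[g]_i[f]_i .
\end{equation}
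Take $N$ so large that $N^{-c_0}e^L\le1/4$, and set $\fa_i^s=\fa_{i,1}-\sum_{k\ge2}s^{k-1}\fa_{i,k}$. Then \eqref{eq:bdd} and the identity in \eqref{eq:coer} hold. Since $\re\langle f,(1-U)f\rangle=\frac12\|f-Uf\|^2$, Proposition \ref{prop:poin} gives
\[
\re\sum_i\fa_i^s(f,f)\ge\big(\tfrac12(\log N)^{-C}-CN^{-c_0}\big)\mathcal E(f).
\]
The constant on the right is positive for large $N$.
\end{proof}

Fix such an $N$. Let $\sx$ be the function equal to $x_i$ on $M_i$. For $\zeta\in\mathbb C^2$ with $|\zeta|\le1/4$, put $U_\zeta=e^{-\zeta\cdot\sx}Ue^{\zeta\cdot\sx}$. Define $\cL_{s,\zeta}$ from $U_\zeta$ as $\cL_s$ was defined from $U$. Then
\[
\langle g,\cL_{s,\zeta}f\rangle=(1-s)\langle g,f\rangle+s\sum_i\fa_i^s\big(e^{-\bar\zeta\cdot(\sx-x_i)}g,\,e^{\zeta\cdot(\sx-x_i)}f\big).
\]
We have $\mathcal E(f)\le C\|f\|^2$ and $\sum_i[(e^{\zeta\cdot(\sx-x_i)}-1)f]_i^2\le C|\zeta|^2\|f\|^2$. By \eqref{eq:aik}, $\cL_{s,\zeta}$ is therefore bounded and analytic in $|s|<2$. By \eqref{eq:bdd}, \eqref{eq:coer}, and Young's inequality,
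\begin{equation}\label{eq:davies}
\re\langle f,\cL_{s,\zeta}f\rangle\ge(1-s-C_2|\zeta|^2)\|f\|^2,\qquad0\le s\le1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Choose $\zeta_0\in(0,1/4]$ with $C_2\zeta_0^2\le1/4$. Let $\zeta\in\R^2$ with $|\zeta|\le\zeta_0$, let $n\ge1$, and put
\begin{equation}\label{eq:s0}
s_0=1-C_2|\zeta|^2-\frac1{4n}.
\end{equation}
By \eqref{eq:davies}, $\|\cL_{s,\zeta}^{-1}\|\le4n$ for $0\le s\le s_0$. Let $h$ be the indicator of $\{|\sx-x_i|\le nL\}$, so that $\|h\|\le Cn$. For small $s$, the identity \eqref{eq:renew} for $U_\zeta$ reads
\[
\sum_{k\ge0}s^k\langle\1_{M_i},U_\zeta^kh\rangle=\langle\1_{M_i},\cL_{s,\zeta}^{-1}h\rangle .
\]
The coefficients on the left are nonnegative, and the right side is analytic near $[0,s_0]$. By Pringsheim's theorem, a power series with nonnegative coefficients is singular at its radius of convergence. So the identity holds at $s=s_0$. Keeping the term $k=n$ gives
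\[
\mathbf E_i\,e^{\zeta\cdot(Z_n-Z_0)}\le Cn^2s_0^{-n}\le Cn^2e^{2C_2|\zeta|^2n}.
\]
For $r\le nL$, apply Chebyshev's inequality in the four coordinate directions with $|\zeta|=cr/n$, and sum over $k\le n$. This yields $\mathbf P_i(\max_{k\le n}|Z_k-Z_0|\ge r)\le Cn^3e^{-cr^2/n}$. For $r>nL$ the probability is zero. At most $1+t/\delta_0$ discs are entered by time $t$, so the theorem follows.
\end{proof}

\subsubsection{Homogenization}\label{sec:hom}
Let the array now be stationary and ergodic. Let $\PP_0$ be its Palm distribution, under which $x_0=0$, and let $\vartheta_j\omega$ be the array recentred at $x_j$. We use the standard facts of Palm theory \cite[Chapter 13]{DV}: the Campbell and inversion formulas, invariance of $\PP_0$ under recentring (mass transport), and the fact that a function invariant under all $\vartheta_j$ is $\PP_0$-a.s.\ constant.

Let $\mu$ be the product of $\PP_0$ and the uniform measure on $M_0$, and let $\cH=L^2(\mu)$. The map $T$ followed by recentring is a $\mu$-preserving bijection $\widehat T$. For $f\in\cH$ and $\xi\in\R^2$, define a function on $M$ by
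\[
f^\xi(j,\ell,\vp)=e^{\ii\xi\cdot x_j}f(\vartheta_j\omega,\ell,\vp).
\]
Translation-covariant operators act on $\cH$ through $f\mapsto f^0$, and we keep their names. For example, $U_\zeta f=e^{\zeta\cdot Z_1}f\circ\widehat T$.

Let $\mathcal G$ be the Hilbert space of random functions $G=\Pi G$ on $M$ with $G_0^\circ=0$ and $\|G\|^2:=\E_0[G]_0^2<\infty$. For $G,G'\in\mathcal G$ and $f\in\Pi\cH$, put
\[
\fa^s(G',G)=\E_0\,\fa_0^s(G',G),\qquad\nabla_\xi f=f^\xi-f_0^\circ\in\mathcal G .
\]
By \eqref{eq:bdd}, the forms $\fa^s$ are bounded and tend to $\fa^1$ in norm as $s\to1$.

The preceding estimates pass to $\cH$. Indeed, apply them to $f^\xi\1_{\{|\sx|\le R\}}$, take the expectation under $\PP$, divide by $R^2$, and let $R\to\infty$. The boundary terms are $O(R)$, because all kernels and weights have finite range or decay exponentially. Thus \eqref{eq:davies} holds on $\Pi\cH$, and
\begin{equation}\label{eq:stat}
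\langle g,\cL_{s,\ii\xi}f\rangle=(1-s)\langle g,f\rangle+s\,\fa^s(\nabla_\xi g,\nabla_\xi f),\qquad
\re\fa^s(\nabla_\xi f,\nabla_\xi f)\ge c_1\|\nabla_\xi f\|^2 .
\end{equation}
The functions $e^{\ii(\xi-\xi')\cdot\sx}$ are weights. Hence Proposition \ref{prop:mem} gives, on $\cH$ and for all real $\xi_0,\dots,\xi_n$,
\begin{equation}\label{eq:memH}
\|\Pi U_{\ii\xi_0}\Pp U_{\ii\xi_1}\cdots\Pp U_{\ii\xi_n}\Pi\|\le N^{-c_0n}.
\end{equation}

\para{The covariance.}
Let $\mathcal P$ be the closure in $\mathcal G$ of the range of $\nabla_0$. For $\eta\in\R^2$ let $\sx_\eta=\eta\cdot\sx\in\mathcal G$. Then
\begin{equation}\label{eq:taylor}
\nabla_{\eps\eta}f=\nabla_0f+\ii\eps\,\sx_\eta f^0+O(\eps^2\|f\|)\quad\text{in }\mathcal G .
\end{equation}
By \eqref{eq:stat}, $\re\fa^1(G,G)\ge c_1\|G\|^2$ on $\mathcal P$. Taking $f=1+\ii\eps g$ and $\xi=\eps\eta$ shows that the same holds on $\sx_\eta+\mathcal P$. By the Lax--Milgram theorem there is a unique $G_\eta\in\sx_\eta+\mathcal P$ with $\fa^1(G',G_\eta)=0$ for all $G'\in\mathcal P$. It is real and linear in $\eta$. Define the symmetric matrix $\Sigma$ by
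\[
\tfrac12\,\eta\cdot\Sigma\eta=\fa^1(\sx_\eta,G_\eta)=\fa^1(G_\eta,G_\eta)\ge c_1\|G_\eta\|^2 .
\]

To see that $\Sigma$ is positive definite, let $j(x)$ index the centre nearest to $x$. For $y\in\R^2$ consider the functional
\[
G\longmapsto\E_0\int_{\{x:\,j(x)=0\}}G^\circ_{j(x+y)}\,dx .
\]
It is bounded on $\mathcal G$, because the Voronoi cells have bounded diameter. By the inversion formula and stationarity, it vanishes on every $\nabla_0f$. On $\sx_\eta$ it equals $\eta\cdot y$ divided by the intensity of the centres. Hence $G_\eta\ne0$ for $\eta\ne0$.

\begin{lm}\label{lm:res}
Let $\lambda>0$, $\eta\in\R^2$, and $s=e^{-\eps^2\lambda}$. If $h_\eps\to1$ in $\Pi\cH$, then
\[
f_\eps:=\eps^2\cL_{s,\ii\eps\eta}^{-1}h_\eps\longrightarrow\big(\lambda+\tfrac12\eta\cdot\Sigma\eta\big)^{-1}\quad\text{in }\cH .
\]
\end{lm}

\begin{proof}
Put $\lambda_\eps=(1-s)/\eps^2$, which tends to $\lambda$, and $\Gamma_\eps=\eps^{-1}\nabla_{\eps\eta}f_\eps$. For all $g\in\Pi\cH$,
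\begin{equation}\label{eq:weak}
\lambda_\eps\langle g,f_\eps\rangle+s\,\fa^s(\eps^{-1}\nabla_{\eps\eta}g,\Gamma_\eps)=\langle g,h_\eps\rangle .
\end{equation}
Taking $g=f_\eps$ shows that $f_\eps$ and $\Gamma_\eps$ are bounded. Pass to a subsequence along which they have weak limits $f$ and $\Gamma$.

By \eqref{eq:taylor}, $\nabla_0f=0$, so $f$ is a constant by ergodicity. Again by \eqref{eq:taylor}, $\Gamma\in\ii f\sx_\eta+\mathcal P$. Multiplying \eqref{eq:weak} by $\eps$ gives $\fa^1(\nabla_0g,\Gamma)=0$ for all $g$, so $\Gamma=\ii fG_\eta$. Taking $g=1$ then gives $(\lambda+\frac12\eta\cdot\Sigma\eta)f=1$.

For strong convergence, fix $g$ and let $p_\eps=f(1+\ii\eps g)$ and $d_\eps=f_\eps-p_\eps$. Then $d_\eps\to0$ weakly, and $\Gamma'_\eps:=\eps^{-1}\nabla_{\eps\eta}p_\eps$ tends strongly to $\Gamma':=\ii f(\sx_\eta+\nabla_0g)$. By \eqref{eq:stat},
\[
\lambda_\eps\|d_\eps\|^2\le\re\big[\langle d_\eps,h_\eps-\lambda_\eps p_\eps\rangle-s\,\fa^s(\Gamma_\eps-\Gamma'_\eps,\Gamma'_\eps)\big]\longrightarrow-\re\fa^1(\Gamma-\Gamma',\Gamma').
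\]
The limit can be made arbitrarily small by the choice of $g$.
\end{proof}

The next lemma handles several times at once. Fix $\lambda_a>0$ and $\eta_a\in\R^2$ for $1\le a\le p$. Put
\[
V_a=e^{-\eps^2\lambda_a}U_{\ii\eps\eta_a},\qquad y_{p+1}=1,\qquad y_a=\eps^2(1-V_a)^{-1}y_{a+1}.
\]

\begin{lm}\label{lm:multi}
As $\eps\to0$, we have $\Pi y_a\to\prod_{b=a}^p(\lambda_b+\frac12\eta_b\cdot\Sigma\eta_b)^{-1}$ in $\cH$.
\end{lm}

\begin{proof}
Applying $\Pp$ to $y_a=V_ay_a+\eps^2y_{a+1}$ and iterating gives
\begin{equation}\label{eq:perp}
\Pp y_a=\sum_{k\ge0}(\Pp V_a)^k\Pp\big(V_a\Pi y_a+\eps^2y_{a+1}\big).
\end{equation}
Applying $\Pi$ to the same equation then gives, with $s=e^{-\eps^2\lambda_a}$,
\[
\cL_{s,\ii\eps\eta_a}\Pi y_a=\eps^2(\Pi y_{a+1}+r_a),\qquad r_a=\sum_{k\ge0}\Pi V_a(\Pp V_a)^k\Pp y_{a+1}.
\]
Substitute \eqref{eq:perp} repeatedly into $r_a$, and recall that $\Pp y_{p+1}=0$. We find
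\[
r_a=\sum_{a<b\le p}\eps^{2(b-a-1)}R_{ab}\,\Pi y_b .
\]
Here $R_{ab}$ is a sum of products $\Pi V\Pp V\cdots\Pp V\Pi$, in which each $V$ is one of $V_a,\dots,V_b$. Each product has $k\ge2$ factors $V$, and there are at most $(k+1)^p$ products for each $k$.

By \eqref{eq:memH} the sum converges uniformly in $\eps$. Hence $R_{ab}$ tends in norm to a convergent linear combination of the $K_k$ with $k\ge2$, which annihilates constants. If $\Pi y_b$ tends to a constant for every $b>a$, it follows that $r_a\to0$. Lemma \ref{lm:res} and downward induction on $a$ finish the proof.
\end{proof}

\subsubsection{Completion of the Proof of Theorem \ref{thm:ip}}\label{sec:com}
Let $Z^\eps$ be the linear interpolation of $Z^\eps(\eps^2n)=\eps Z_n$.

\para{Tightness.}
Repeat the argument after \eqref{eq:s0} on $\cH$, with the constant function on both sides. It gives $\sum_{k\le n}\mu(e^{\zeta\cdot Z_k})\le Cne^{2C_2|\zeta|^2n}$. The increments of $Z$ are stationary under $\mu$, so
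\[
\mu(e^{\zeta\cdot Z_n/2})\le\tfrac12\mu(e^{\zeta\cdot Z_k})+\tfrac12\mu(e^{\zeta\cdot Z_{n-k}}),\qquad0\le k\le n .
\]
Average over $k$ and take $|\zeta|=\zeta_0n^{-1/2}$. This yields $\mu(|Z_n|^4)\le Cn^2$. By Kolmogorov's criterion, $Z^\eps$ is tight under $\mu$.

\para{Identification of the limit.}
Let $h$ be a bounded probability density on $M_0$ that is a trigonometric polynomial in $\vp$, and take $N$ so large that $\Pi h=h$. Let $Q^\eps_\omega$ be the law of $Z^\eps$ in the array $\omega$ with initial density $h$. The means of these random measures under $\PP_0$ are tight, so the random measures themselves are tight. Let $Q$ be a subsequential limit in distribution.

For a continuous path $w$ put
\[
\Phi(w)=\int_{\R_+^p}\exp\sum_{a=1}^p\Big(-\lambda_as_a+\ii\eta_a\cdot\big[w(s_1+\dots+s_a)-w(s_1+\dots+s_{a-1})\big]\Big)ds .
\]
This functional is bounded and continuous. Expanding the resolvents shows that $y_1$ is a Riemann sum for $\Phi(Z^\eps)$. The error is $O(\eps)$, since the steps of $Z$ are bounded. Because $\int hy_1=\int h\,\Pi y_1$, Lemma \ref{lm:multi} gives
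\[
Q(\Phi)=\prod_{a=1}^p\big(\lambda_a+\tfrac12\eta_a\cdot\Sigma\eta_a\big)^{-1}
\]
almost surely, simultaneously for all $p$ and all rational parameters. By uniqueness of Laplace and Fourier transforms, $Q$ is almost surely the law of $w^\Sigma$. Thus $Q^\eps_\omega$ converges to this law in $\PP_0$-probability. The choice $h=1$ shows that $\Sigma$ does not depend on $N$.

\para{Ergodicity and the time change.}
Let $P_*$ be the projection of $\cH$ onto the $\widehat T$-invariant functions, and let $g\in\Pi\cH$. By \eqref{eq:renew} and the mean ergodic theorem, $g_s:=(1-s)\cL_s^{-1}g$ tends to $\Pi P_*g$ as $s\to1$. By \eqref{eq:stat}, $\|\nabla_0g_s\|^2\le C(1-s)\|g\|^2$ for $s\ge1/2$. Hence $\Pi P_*g$ is constant. This holds for all larger $N$ as well, so $P_*g$ is constant. Such $g$ are dense, and therefore $\widehat T$ is ergodic.

It follows that $t_n/n\to\bar\tau:=\mu(t_1)$ almost surely. Together with tightness, this shows that $X^\eps_t-Z^\eps(t/\bar\tau)\to0$ locally uniformly in $\mu$-probability. So $X^\eps$ has the asserted limit, with $D=\Sigma/\bar\tau$, under $\PP_0$ and for the densities $h$ above.

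\para{General initial laws.}
Let $d_\eps(\omega,h)$ be the bounded Lipschitz distance between the law of $X^\eps$ with initial density $h$ on $M_0$ and the law of $w^D$. It is bounded, convex in $h$, and Lipschitz in $h\in L^1$. By Campbell's formula,
\[
\E\sum_{|x_i|\le R}d_\eps(\vartheta_i\omega,h)\longrightarrow0
\]
for every $R$ and every density $h$ considered above. By Fej\'er's theorem, countably many such densities are dense in $L^1$ among all densities. Decompose $\nu_\omega$ over the sets $M_i$, discard the discs with $|x_i|>R$, and approximate the remaining conditional densities by members of a large finite subfamily. The error is small in $\PP$-probability, uniformly in $\eps$. Theorem \ref{thm:ip} follows. \qed

\begin{proof}[Proof of Corollary \ref{cor:rec}]
Conze \cite{Co} and Schmidt \cite{Sc} proved the following. If the partial sums $Z_n$ of a stationary ergodic sequence in $\R^2$ are such that $Z_n/\sqrt n$ converges in law to a centred Gaussian, then $\liminf|Z_n|=0$ almost surely. We have verified these hypotheses under $\mu$. Since the centres are separated, $Z_n=0$ infinitely often. Campbell's formula extends this to every disc of $\PP$-almost every array.
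\end{proof}

\section{Large Deviations for Periodic Arrays}\label{sec:per}
For periodic arrays, the bound of Theorem \ref{thm:gauss} can be replaced by an exact rate near zero velocity. A periodic array with a uniform random shift is stationary and ergodic. In this case $\mu$ is the uniform measure on the finitely many sets $M_i$ in one period.

\begin{thm}\label{thm:ldp}
Suppose that the array is periodic, that Assumptions {\rm\ref{asp:geo}} and {\rm\ref{asp:irr}} hold, and that the transit times $\tau_i$ are H\"older continuous. Then there is a real analytic function
\[
\mathbb I(v)=\tfrac12\,v\cdot D^{-1}v+O(|v|^3)
\]
on a neighbourhood of $0\in\R^2$ such that, for every $v$ in this neighbourhood,
\[
\lim_{\delta\to0}\limsup_{t\to\infty}\frac1t\log\mu\big(|X_t/t-v|<\delta\big)
=\lim_{\delta\to0}\liminf_{t\to\infty}\frac1t\log\mu\big(|X_t/t-v|<\delta\big)=-\mathbb I(v).
\]
\end{thm}

\subsection{Proof of Theorem \ref{thm:ldp}}
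We use the usual perturbation of a simple eigenvalue, as in \cite{RY} for hard scatterers.

\para{An analytic family.}
Suppose that the particle enters $B_i$ with impact parameter $\ell$ and leaves for $B_j$ in direction $\vp$. Put
\[
\tilde\tau=\tau_i(\ell)-2\sqrt{1-\ell^2}+(x_j-x_i)\cdot e(\vp).
\]
The Birkhoff sums $\tilde t_n$ of $\tilde\tau$ satisfy $|\tilde t_n-t_n|\le1$. For complex $\lambda,\zeta$ with $|\lambda|,|\zeta|\le1$, let
\[
U_{\lambda,\zeta}=e^{\zeta\cdot(Z_1-Z_0)-\lambda\tilde\tau}\,U=w_\lambda\,\sS\,\sF_{\lambda,\zeta},
\]
where $w_\lambda=e^{-\lambda(\tau_i(\ell)-2\sqrt{1-\ell^2})}$ and $\sF_{\lambda,\zeta}=e^{(\zeta-\lambda e(\vp))\cdot(x_j-x_i)}\sF$.

The extra factor in $\sF_{\lambda,\zeta}$ is bounded, and its values at the two points compared in \eqref{eq:star} differ by $O(\rho)$. Hence \eqref{eq:f2} holds for $\sF_{\lambda,\zeta}$ and its adjoint. The bounded factor $w_\lambda$ commutes with $\Pi_N$ and $\sS$. By H\"older continuity, its commutator with $\sA_\rho$ has norm at most $C\rho^c$. So Lemma \ref{lm:peak} holds for $U_{\lambda,\zeta}$ with a smaller $\sigma$. Proposition \ref{prop:mem} then holds with a smaller $c_0$ and an extra factor $C^n$.

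For large $N$, the operator
\[
\cL(\lambda,\zeta)=1-\sum_{k\ge1}\Pi U_{\lambda,\zeta}(\Pp U_{\lambda,\zeta})^{k-1}\Pi
\]
on $\Pi\cH$ is therefore analytic in $(\lambda,\zeta)$. At the origin, it and its adjoint annihilate constants. There it is also coercive on the orthogonal complement of the constants, by \eqref{eq:stat} and because a period contains finitely many discs. Its Schur complement $\Xi(\lambda,\zeta)$ on the constants is thus analytic near the origin, and $\langle1,\cL^{-1}1\rangle=1/\Xi$ whenever $\cL$ is invertible.

We have $\Xi(0,0)=0$ and $\partial_\lambda\Xi(0,0)=\langle1,\partial_\lambda\cL(0,0)1\rangle=\bar\tau$. The terms with $k\ge2$ do not contribute, since one of their two end factors is not differentiated. By the implicit function theorem, the zeros of $\Xi$ near the origin form an analytic graph $\lambda=\Lambda(\zeta)$, which is real for real $\zeta$.

\para{The logarithmic moment generating function.}
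If $\delta_0\re\lambda>L|\re\zeta|$, the norms of $U_{\lambda,\zeta}^n$ are summable. Near the origin, \eqref{eq:renew} then gives
\begin{equation}\label{eq:Xi}
\sum_{n\ge0}\mu\big(e^{\zeta\cdot Z_n-\lambda\tilde t_n}\big)=\frac1{\Xi(\lambda,\zeta)} .
\end{equation}
Take $\lambda=\eps^2$ and $\zeta=\ii\eps\eta$. By Section \ref{sec:com}, $\eps^2$ times the left side tends to $(\bar\tau+\frac12\eta\cdot\Sigma\eta)^{-1}$. Comparing with the Taylor expansion of $\Xi$, we get $\Lambda(\zeta)=\frac12\zeta\cdot D\zeta+O(|\zeta|^3)$.

Now fix a small real $\zeta$. The left side of \eqref{eq:Xi} is the Laplace transform in $\lambda$ of a positive measure. By Landau's theorem it is singular at its abscissa of convergence. So \eqref{eq:Xi} extends to all small real $\lambda>\Lambda(\zeta)$, with a simple pole at $\Lambda(\zeta)$. Karamata's Tauberian theorem \cite[Section XIII.5]{Fe} gives, for some $c_\zeta>0$,
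\[
\sum_{n\ge0}\mu\big(e^{\zeta\cdot Z_n-\Lambda(\zeta)\tilde t_n};\ \tilde t_n\le t\big)\sim c_\zeta t\qquad(t\to\infty).
\]
The part with $t<\tilde t_n\le(1+\delta)t$ is therefore asymptotic to $c_\zeta\delta t$. For large $t$, every trajectory has between $1$ and $Ct$ such indices $n$, and each satisfies $|Z_n-X_t|\le C\delta t$. Letting $t\to\infty$ and then $\delta\to0$, we obtain
\[
\lim_{t\to\infty}t^{-1}\log\mu(e^{\zeta\cdot X_t})=\Lambda(\zeta).
\]

\para{Local LDP.}
Since $D$ is positive definite, every small $v$ equals $\nabla\Lambda(\zeta)$ for a unique small $\zeta$, which depends analytically on $v$. Put $\mathbb I(v)=\zeta\cdot v-\Lambda(\zeta)$. Chebyshev's inequality gives the upper bound. Under the measure tilted by $e^{\zeta\cdot X_t}$, the differentiability of $\Lambda$ at $\zeta$ implies that $X_t/t\to v$ in probability. This gives the lower bound. \qed

\section{Examples}\label{sec:ex}
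We now show that Assumption \ref{asp:irr} holds for typical weak radial potentials. This gives the result announced in the introduction.

\subsection{Stochastic Acceleration among Weak Radial Potentials}
Fix $\beta\in(1/2,1)$ and put $\alpha=\beta-1/2$. Let $\mathcal W_\beta$ consist of the functions $W\in C([0,1])\cap C^1((0,1])$ with $W(1)=0$ for which $\sqrt r\,W'(r)$ extends to an $\alpha$-H\"older function on $[0,1]$ vanishing at both ends. The norm of $W$ is the H\"older constant of this function. We extend $W$ by zero to $r>1$. Every smooth radial potential supported in the unit disc has its profile in $\mathcal W_\beta$.

Let $\phi(y)=y^2(1-y)^2$ on $[0,1]$ and $\phi=0$ elsewhere. Given any $W_*\in\mathcal W_\beta$ and any $\xi_*>0$, put
\begin{equation}\label{eq:series}
W(r)=W_*(r)+\sum_{p\ge1}\ \sum_{k=1}^{2^p-1}\xi_{pk}\,2^{-p\beta}k^{-1/2}\phi(2^pr-k),
\end{equation}
where the $\xi_{pk}$ are independent and uniform on $[-\xi_*,\xi_*]$. Level $p$ adds to $\sqrt r\,W'$ a function bounded by $C\xi_*2^{-p\alpha}$, with Lipschitz constant at most $C\xi_*2^{p(1-\alpha)}$. Hence $\|W-W_*\|\le C\xi_*$ for all values of the coefficients. The profile is sampled once and is then used at every centre.

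\begin{thm}\label{thm:ex}
There is $E_0=E_0(\beta,W_*,\xi_*)$ such that almost every profile \eqref{eq:series} has the following properties, simultaneously for all $E\ge E_0$ and $q_->0$. Let $V$ be given by \eqref{eq:alloy}, where the centres satisfy Assumption {\rm\ref{asp:geo}} and $q_-\le|q_i|\le1$.
\begin{itemize}
\item[\rm(i)] For Liouville-almost every initial condition of energy $E$, equation \eqref{eq:newton} has a unique global $C^2$ solution. The Gaussian bound of Theorem {\rm\ref{thm:gauss}} holds.
\item[\rm(ii)] Suppose that $\{(x_i,q_i)\}$ is stationary and ergodic, with nonrandom $\delta_0$, $H$, and $q_-$. For every absolutely continuous initial law on the energy surface, $\eps X_{t/\eps^2}$ converges to a nondegenerate Brownian motion in the sense of Theorem {\rm\ref{thm:ip}}. Almost every trajectory is recurrent.
\item[\rm(iii)] If the array is periodic, the local LDP of Theorem {\rm\ref{thm:ldp}} holds.
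\end{itemize}
In particular, the profiles with these properties are dense in $\mathcal W_\beta$.
\end{thm}

In the rest of this subsection, constants may depend on $\beta$, $W_*$, and $\xi_*$.

\subsubsection{Motion in One Disc}
Put $a=q_i/E$, $n(r)=\sqrt{1-aW(r)}$, and $u(r)=rn(r)$. With unit speed outside the disc, the equation of motion is $\ddot X=\frac12\nabla n^2$ and the speed is $n$. We have
\begin{equation}\label{eq:uprime}
u'=n-\frac{a\sqrt r}{2n}\big(\sqrt r\,W'\big).
\end{equation}
Choose $a_0>0$ so that $n,u'\in[1/2,2]$ whenever $|a|\le a_0$, for all values of the coefficients. Set $E_0=1/a_0$.

Away from the centre the force is continuous and central. Every solution therefore conserves energy and the angular momentum $\ell$, and it satisfies
\[
r^2\dot r^2=u(r)^2-\ell^2,\qquad\frac d{dt}(r\dot r)=nu'\ge\frac14 .
\]
For $\ell\ne0$ the solution avoids the centre, $\dot r$ vanishes at most once, and the particle leaves the disc in bounded time. Separation of variables determines $r(t)$, and then the polar angle, uniquely. The transit time is
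\[
\tau(\ell)=2\int_0^{\sqrt{1-\ell^2}}\frac1{nu'}\bigg|_{u=\sqrt{\ell^2+s^2}}\,ds,
\]
which is H\"older continuous by \eqref{eq:uprime}.

Let $r(u)$ be the inverse of $u(r)$. Subtracting the polar angle swept in free motion from the one swept here gives the deflection
\begin{equation}\label{eq:abel}
\Theta(\ell)=2\ell\int_\ell^1\frac{h'(u)\,du}{\sqrt{u^2-\ell^2}},\qquad h(u)=\log\frac{r(u)}u,\qquad0<\ell<1,
\end{equation}
and $\Theta(-\ell)=-\Theta(\ell)$.

We also need continuity in the coupling, which we indicate by a superscript. We have $|(h^a)'(u)|\le C/u$ and $|h^a-h^{a'}|\le C|a-a'|$. Split \eqref{eq:abel} at $u=\ell(1+|a-a'|)$, and integrate by parts in the outer part if it is nonempty. This gives
\begin{equation}\label{eq:acont}
\sup_\ell|\Theta^a(\ell)-\Theta^{a'}(\ell)|\le C|a-a'|^{1/2}.
\end{equation}

\subsubsection{The Effect of One Coefficient}
Fix a level $p$ and put $\delta=2^{-p}$. The intervals $I_k=u([k\delta,(k+1)\delta])$ have length comparable to $\delta$. They do not depend on the coefficients of level $p$, since $\phi(0)=\phi(1)=0$. For a point of $I_k$, let $y\in[0,1]$ denote its relative position in $I_k$. Define
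\[
\Psi(y)=\int_y^1\frac{\phi'(t)\,dt}{\sqrt{t-y}} .
\]
Then $\Psi^2$ is a nonzero polynomial of degree seven, so $\int_0^1|\Psi|^{-1/4}dy<\infty$.

\begin{lm}\label{lm:bump}
Fix all coefficients except $\xi=\xi_{pk}$, and indicate its value by a subscript. For $\ell\in I_k$,
\[
\Theta_\xi(\ell)-\Theta_0(\ell)=\delta^\beta\Big(c(\ell)\,a\,\xi\,\Psi(y)+O\big(\delta^{\alpha/2}+k^{-1}\big)\Big),
\]
where $c(\ell)\in[1/C,C]$ does not depend on $\xi$.
\end{lm}

\begin{proof}
Put $b=\delta^\beta k^{-1/2}$, so that $kb=\delta^\alpha\sqrt{k\delta}\le\delta^\alpha$. The values of $n$ and $u'$ at $r=k\delta$ do not depend on $\xi$. By \eqref{eq:uprime} and the bound on $\|W\|$, both $n_\xi$ and $u'_\xi$ vary by $O(kb)$ on $[k\delta,(k+1)\delta]$. In particular, $r_\xi(u)/\delta-k=y+O(\delta^\alpha)$ on $I_k$.

The function $g=h_\xi-h_0=\log(r_\xi/r_0)$ vanishes outside $I_k$. On $I_k$ we have $u_0(r_0)=u_\xi(r_\xi)$, and so
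\[
u_0(r_\xi)-u_0(r_0)=u_0(r_\xi)-u_\xi(r_\xi)=\frac{a\,\xi\,b\,r_\xi\,\phi(r_\xi/\delta-k)}{(n_0+n_\xi)(r_\xi)} .
\]
Let $c_k=1/(2nu')(k\delta)$. It follows that, as a function of $y$,
\[
g=c_k\,a\,\xi\,b\,\phi+R,\qquad|R|\le Cb\,\delta^\alpha .
\]
Moreover,
\[
\frac{dg}{du}=\frac1{r_\xi u_\xi'(r_\xi)}-\frac1{r_0u_0'(r_0)}=O\Big(\frac{kb}{k\delta}\Big).
\]
Hence the derivatives of $g$ and $R$ with respect to $y$ are $O(b)$.

On $I_k$ we have $u+\ell=2\ell(1+O(1/k))$. Thus \eqref{eq:abel} gives
\[
\Theta_\xi(\ell)-\Theta_0(\ell)=\sqrt{\frac{2\ell}{|I_k|}}\,\Big(c_k\,a\,\xi\,b\,\Psi(y)+\int_y^1\frac{R'(t)\,dt}{\sqrt{t-y}}+O(b/k)\Big).
\]
Split the integral at $t=y+\delta^\alpha$, and integrate by parts in the outer part if it is nonempty. Both parts are $O(b\,\delta^{\alpha/2})$. Finally, $\ell/|I_k|$ is comparable to $k$, and $b\sqrt k=\delta^\beta$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:ex}}
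We first verify \eqref{eq:irr}. Fix $\theta\in(\beta,1)$, and choose $\eta>0$ with $(\theta-\eta)/\beta\ge1+4\eta$ and $4\eta\le\alpha$. Let $\rho\in\mathcal R$ be small, and fix
\[
J\in\mathcal J_\rho,\qquad\rho^{-\theta}\le|m|\le\rho^{-1},\qquad\rho^{\eta/2}\le|a|\le a_0 .
\]
Choose the level $p$ so that $\rho^{-\eta}\le|m|\delta^\beta\le2\rho^{-\eta}$. Then $\delta\le C\rho^{1+4\eta}$.

Since $\Theta$ is odd, it is enough to estimate the integral over $J\cap(0,1)$. Consider the indices $k\ge\rho^{-2\eta}$ with $I_k\subset J$. There are at most $C\rho/\delta$ of them, and their intervals cover $J\cap(0,1)$ up to a set of length $C\rho^{1+2\eta}$. Put $Y_k=\int_{I_k}e^{\ii m\Theta(\ell)}d\ell$.

Condition on all levels other than $p$, and reveal the $\xi_{pk}$ in decreasing order of $k$. By \eqref{eq:abel}, $Y_k$ does not depend on $\xi_{pk'}$ for $k'<k$. The error term in Lemma \ref{lm:bump} changes the phase $m\Theta$ by at most $C\rho^\eta$. The mean $\overline Y_k$ of $Y_k$ over the uniform variable $\xi_{pk}$ therefore satisfies
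\[
|\overline Y_k|\le C\delta\rho^\eta+C\delta\int_0^1\min\Big(1,\frac{\rho^\eta}{|a\Psi(y)|}\Big)dy\le C\delta\rho^{\eta/8}.
\]
The variables $Y_k-\overline Y_k$ are martingale differences bounded by $C\delta$. By the Azuma--Hoeffding inequality, the modulus of their sum exceeds $\rho^{1+\eta}$ with probability at most
\[
4\exp\big(-c\rho^{1+2\eta}/\delta\big)\le4\exp\big(-c'\rho^{-2\eta}\big).
\]
Outside this event and its counterpart for $J\cap(-1,0)$, the left side of \eqref{eq:irr} is at most $C\rho^{\eta/8}$.

Apply this bound to all $J$, all $m$, and all $a$ in a grid of mesh $\rho^4$. The number of cases is polynomial in $1/\rho$, so the failure probabilities are summable over $\rho\in\mathcal R$. By \eqref{eq:acont}, moving $a$ off the grid changes the phase by $O(\rho)$. The Borel--Cantelli lemma now shows that, almost surely, \eqref{eq:irr} holds with $\gamma=\eta/9$ for all small $\rho$ and all $\rho^{\eta/2}\le|a|\le a_0$. Thus Assumption \ref{asp:irr} holds uniformly for $q_-/E\le|a|\le a_0$. The exceptional set of profiles does not depend on $E$, on $q_-$, or on the array.

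It remains to pass from $M$ to the energy surface. Almost every trajectory enters a new disc within bounded time, and we claim that an absolutely continuous initial law gives an absolutely continuous law of this entrance. For a start outside the discs this is clear. For a start inside a disc, use the radius $r$, the polar angle $\vartheta$, and the angle $\chi$ between the radius and the velocity. The outgoing line has $\ell=u(r)\sin\chi$, and its direction is $\vartheta$ plus a function of $(r,\chi)$. The claim follows from Fubini's theorem.

Since $T$ preserves measure, almost no trajectory is ever tangent to a disc or aimed at a centre. So almost every trajectory is global and unique. The other assertions now follow from Theorems \ref{thm:ip}, \ref{thm:gauss}, and \ref{thm:ldp} and Corollary \ref{cor:rec}. \qed

\subsection{Random and Periodic Crystals}
Take a triangular lattice whose spacing $d_0$ lies in $(2,4/\sqrt3)$. Its most widely separated parallel rows are $d_0\sqrt3/2<2$ apart. By compactness, every sufficiently long segment passes within a fixed distance less than one of a lattice point. Hence Assumption \ref{asp:geo} holds, and it survives uniformly small displacements of the centres.

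Give the centres independent identically distributed small displacements and independent charges $\pm1$, and shift the whole array uniformly over a period. This is a classical alloy model. For almost every profile \eqref{eq:series}, Theorem \ref{thm:ex} shows that the particle is recurrent and has a Brownian limit at every fixed energy $E\ge E_0$. The same is true if the charges form any stationary ergodic field, however strongly correlated.

With no displacements and equal charges, the potential is periodic. If the profile is smooth, a set of positive measure moves ballistically at high energy \cite{AK}. After almost every perturbation \eqref{eq:series} of the profile, however small, the motion has a nondegenerate Brownian limit and satisfies the local LDP of Theorem \ref{thm:ldp}.

\end{document}
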